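\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\W}{{\mathcal W}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Intervals in the spectrum]{Intervals in the spectrum of analytic quasi-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the ten martini property fails for analytic potentials at every irrational frequency. There are non-constant one-frequency potentials, arbitrarily small on any given strip, whose spectrum contains an interval. Moreover, every analytic potential with some absolutely continuous spectrum is a limit of such potentials on a fixed strip. We combine the two half line $m$ functions into one holomorphic function, as in \cite{RZ}, and solve the Riccati equation for this function and the potential simultaneously.
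\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the \textit{one-frequency Schr\"odinger operators}
\[
(H_xu)(n)=u(n+1)+u(n-1)+v(x+n\alpha)u(n)
\]
on $\ell^2(\Z)$. Here $x\in\T=\R/\Z$, the frequency $\alpha$ is irrational, and $v$ is real valued and analytic. The spectrum does not depend on $x$, and we denote it by $\Sigma(v)$. The transfer matrix is
\[
S_{z,v}(x)=\begin{pmatrix} z-v(x)&-1\\1&0\end{pmatrix},
\]
and $L(z)$ is its Lyapunov exponent. We write $e(x)=e^{2\pi ix}$ and measure analyticity in the Banach algebras $\W_h$ of functions $f=\sum\widehat f_je(jx)$ with
\[
\|f\|_h=\sum_{j\in\Z}e^{h|j|}|\widehat f_j|<\infty .
\]

For $z\in\C^+$, let $f_\pm$ be the solutions of $H_xu=zu$ that are square summable near $\pm\infty$. The \textit{half line $m$ functions} are $m_\pm(z)=\mp f_\pm(1)/f_\pm(0)$, and $H_x$ is \textit{reflectionless} on an interval $I$ if $m_+=-\overline{m_-}$ almost everywhere on $I$. In that case, $m_+(z)$ and $-\overline{m_-(\overline z)}$ are two pieces of one function $M$ that is holomorphic across $I$. This is the starting point of the work of Remling and Zeng \cite{RZ} on Dirac operators, and of its predecessor \cite{HMcBR}. We will use the following converse.

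\begin{Lemma}\label{L1.1}
Let $G$ be an open disk centered on the real axis, and let $I=G\cap\R$. Suppose that $M:\T\times G\to\C\setminus\R$ is continuous, holomorphic in $z$, and solves the Riccati equation
\begin{equation}\label{ric}
M(x,z)+\frac1{M(x-\alpha,z)}=v(x)-z .
\end{equation}
Then $I\subseteq\Sigma(v)$, and every $H_x$ is reflectionless on $I$, with purely absolutely continuous spectrum there.
\end{Lemma}
\begin{proof}
After replacing $M$ by $\overline{M(x,\overline z)}$ if necessary, we have $\Im M>0$. The recursion $u(0)=1$, $u(n+1)=-M(x+n\alpha,z)u(n)$ defines a solution of $H_xu=zu$. The positive numbers $W_n=|u(n)|^2\Im M(x+n\alpha,z)$ satisfy $W_{n-1}-W_n=|u(n)|^2\Im z$. So $u$ is square summable near $+\infty$ if $\Im z>0$, and near $-\infty$ if $\Im z<0$.

Hence $m_+(z)=M(x,z)$ and $m_-(z)=-\overline{M(x,\overline z)}$ on $G\cap\C^+$, and $H_x$ is reflectionless on $I$. The Green function
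\[
\langle\delta_0,(H_x-z)^{-1}\delta_0\rangle=\frac{-1}{m_+(z)+m_-(z)}
\]
continues holomorphically to $G$, with the values $i/(2\Im M)$ on $I$. So the spectral measure of $\delta_0$ is absolutely continuous on $I$, with positive density. The same is true of $\delta_n$, since $x$ was arbitrary.
\end{proof}

Note that \eqref{ric} says that $S_{z,v}(x)$ maps the line through $(-M(x-\alpha,z),1)^t$ to the line through $(-M(x,z),1)^t$. So what the lemma asks for is a holomorphic family of non-real invariant lines.

The \textit{ten martini problem} asked for a proof that $\Sigma(v)$ is a Cantor set for $v=2\lambda\cos2\pi x$, $\lambda\ne0$, and all irrational $\alpha$. It was solved by Avila and Jitomirskaya \cite{AJ1}, following Puig \cite{Puig}. Their proof also continues the $m$ function through an interval, in order to reach a contradiction.

Cantor spectrum is now known much more widely. It holds for typical small analytic potentials at Diophantine frequencies \cite{AJ2}, and for the type I operators of Ge, Jitomirskaya, and You \cite{GJY1,GJY2}. In the regime $L>0$, it was proved for almost all frequencies in \cite{GS}, for fixed Diophantine frequencies in \cite{HSY}, and for all irrational frequencies in \cite{GJY3}. Intervals do occur if there are several frequencies \cite{GSV}, or if one admits Jacobi matrices, where the finite gap theory provides examples \cite{Teschl}.

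This leaves the question of whether the spectrum is a Cantor set for \textit{every} non-constant analytic $v$. An affirmative answer was put forward as the most natural conjecture in \cite[Section 1.1]{GJY1}, where it is noted that no counterexample was known. In the more recent paper \cite{GJY3}, the same authors no longer expect it. We also have a recollection, which we cannot document, that subcritical examples with intervals have been announced by Argentieri and Avila; we have seen neither a statement nor a proof. We show here that the answer is negative at every irrational frequency, Liouville frequencies included.

\begin{Theorem}\label{T1.2}
Let $\alpha$ be irrational, and let $h,\epsilon>0$. There is a non-constant real potential with $\|v\|_h<\epsilon$ such that $\Sigma(v)$ contains an open interval. On this interval, every $H_x$ is reflectionless and has purely absolutely continuous spectrum.
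\end{Theorem}

Such examples are not confined to small potentials. Up to a null set of energies, they can be produced wherever the Lyapunov exponent vanishes.

\begin{Theorem}\label{T1.3}
Let $\alpha$ be irrational, and let $v$ be real analytic and non-constant. For Lebesgue almost every $E\in\R$, the following are equivalent:

{\rm(a)} $L(E)=0$;

{\rm(b)} there are $h>0$ and real $v_n$ with $\|v_n-v\|_h\to0$ such that $E$ is an interior point of each $\Sigma(v_n)$.
\end{Theorem}

The new part is that (a) implies (b). The converse is a quick consequence of the preprint \cite{GJY3}, which is used nowhere else in our proofs. By the Ishii--Pastur theorem, (a) holds on a set of positive measure whenever there is absolutely continuous spectrum. So all such potentials, for example $2\lambda\cos2\pi x$ with $0<|\lambda|<1$, are limits of potentials whose spectrum contains an interval.

Both theorems will follow from a more precise statement. Let $R_\psi$ denote the rotation by the angle $2\pi\psi$.

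\begin{Definition}
An energy $E\in\R$ is \textit{$h$-elliptic} for $v\in\W_h$ if there are $B:\T\to\mathrm{SL}(2,\R)$ and $\psi:\T\to\R$, both in $\W_h$, such that
\[
B(x+\alpha)^{-1}S_{E,v}(x)B(x)=R_{\psi(x)} .
\]
\end{Definition}

\begin{Theorem}\label{T1.4}
For every irrational $\alpha$ there is a $\gamma\in(0,1)$ with the following property. Let $h>0$, let $v\in\W_h$ be real and non-constant, and let $E$ be $h$-elliptic. Then there are real potentials $\widetilde v$, with $\|\widetilde v-v\|_{\gamma h}$ arbitrarily small, that satisfy the hypothesis of Lemma \ref{L1.1} on a disk about $E$.
\end{Theorem}

Let us explain what we take from \cite{RZ} and what must be added. There, following \cite{HMcBR,Mar}, a reflectionless operator is given. One pulls $M$ back by a Joukowski type map and compares coefficients in the Riccati equation to obtain information on the potential. We run this procedure backwards, with both $M$ and $v$ unknown.

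In the linearized equation, the $j$th Fourier coefficient must be divided by a function of the energy that vanishes at the location of the $j$th gap. We can use $v$ to make the numerator vanish there as well. However, these locations are dense, so the division is unbounded near the points where the boundary of the domain of $M$ crosses the spectrum.

We therefore first open two very narrow gaps, by resonant harmonics in the spirit of \cite{MP}, and continue $M$ around both edges of the band between them. The resulting double cover is an annulus whose boundary avoids the spectrum. The division is now bounded, and a contraction argument closes all gaps inside the band at once. Only one scale of small divisors is ever met, which is why $\alpha$ is unrestricted.

In Section 2, we rewrite the problem as a discrete canonical system. Section 3 introduces a Dirac equation with two narrow gaps, which supplies the annulus. In Section 4, we conjugate our system to this model, up to a very small error. Section 5 removes the error and proves Theorem \ref{T1.4}. The other two theorems are deduced in Section 6.

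\section{Schr\"odinger cocycles and canonical systems}
We will have to solve three nonlinear equations, and the following standard lemma handles all of them.

\begin{Lemma}\label{L2.1}
Let $\mathcal L$ be a bounded operator between complex Banach spaces that has a linear right inverse of norm at most $K$. Let $\mathcal N$ be holomorphic on $\{\|u\|<r\}$, with $\|\mathcal N(u)\|\le r/(4K)$. Then $\mathcal Lu+\mathcal N(u)=0$ has a solution with $\|u\|\le r/2$. If the spaces carry antilinear isometric involutions that commute with $\mathcal L$ and $\mathcal N$, then $u$ may be taken invariant.
\end{Lemma}
\begin{proof}
Let $\mathcal K$ be the right inverse. If involutions are given, average $\mathcal K$ with its conjugate, so that it commutes with them. The map $f\mapsto-\mathcal N(\mathcal Kf)$ is holomorphic on $\|f\|<r/K$ and bounded by $r/(4K)$. By Cauchy's estimate, it is a contraction of the ball $\|f\|\le r/(2K)$. Iterate it, starting from $0$, and take $u=\mathcal Kf$ for the fixed point $f$.
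\end{proof}

Our first step makes all solutions at the energy $E$ quasi-periodic. It rests on the known fact that cocycles near a Schr\"odinger cocycle are conjugate to Schr\"odinger cocycles; compare \cite{ABD,AJ2}. We include a proof.

\begin{Proposition}\label{P2.2}
Under the assumptions of Theorem \ref{T1.4}, there are real $v_1$, arbitrarily close to $v$ in $\W_h$, and $B_1:\T\to\mathrm{SL}(2,\R)$ in $\W_h$ such that $S_{E,v_1}(x)B_1(x)=B_1(x+\alpha)$.
\end{Proposition}
\begin{proof}
Write $S=S_{E,v}$ and $N_0=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$, so that $S_{E,v+g}=S(1+gN_0)$. For small $g$ and small traceless $X$ in $\W_h$, put
\[
\Phi(X,g)=\log\left(S^{-1}e^{-X(\cdot+\alpha)}S_{E,v+g}\,e^{X}\right).
\]
This is traceless. The derivative of $\Phi$ at $0$ is $X-\mathcal TX+gN_0$, with $\mathcal TX=S^{-1}X(\cdot+\alpha)S$. We claim that it has a bounded right inverse.

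Let $N_n=\mathcal T^nN_0$, $n\ge0$. We have $fN_n=\mathcal T^n(f(\cdot-n\alpha)N_0)$, and $\mathcal T^n-1$ is divisible by $1-\mathcal T$. So it suffices to write an arbitrary traceless $F$ as a finite sum $\sum f_nN_n$, with $f_n\in\W_h$ depending linearly and boundedly on $F$.

The matrix $N_n(x)$ is nilpotent, and its kernel consists of the initial values of the solutions that vanish at $n$. If $v(x+(n+1)\alpha)\ne E$, then $N_n,N_{n+1},N_{n+2}$ have distinct kernels at $x$, so they form a basis of the traceless matrices. This happens for some $n$ at every point of the strip $|\Im x|\le h/(2\pi)$, because $v$ is not constant on any horizontal line. This strip, modulo $1$, is the maximal ideal space of $\W_h$. So finitely many of the determinants of these triples generate the unit ideal, and Cramer's rule gives the required representation.

By Lemma \ref{L2.1}, every $\mathrm{SL}(2,\R)$ valued $\widetilde S$ close to $S$ in $\W_h$ now has the form $e^{-X(\cdot+\alpha)}S_{E,v+g}e^X$, with small real $X,g$. We take $\widetilde S=B(\cdot+\alpha)R_{\psi_1}B^{-1}$, where $\psi_1$ is a real trigonometric polynomial close to $\psi$ with mean value in $\alpha\Z+\Z$. Then $\psi_1(x)\equiv\chi(x+\alpha)-\chi(x)\bmod1$, where $\chi$ is the sum of an integer multiple of $x$ and a trigonometric polynomial. So $v_1=v+g$ and $B_1=e^XBR_\chi$ have the desired properties.
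\end{proof}

We fix such a pair and call it $v,B$ again. As in \cite[Section 2]{RZ}, variation of constants now produces a canonical system. If $u^t=(u_1,u_2)$ is the first row of $B$, then
\[
B(x+\alpha)^{-1}S_{E+\zeta,v+g}(x)B(x)=1+(g(x)-\zeta)Ju(x)u(x)^t,\quad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
The second row of $B$ is $u(x-\alpha)^t$, so $u_1,u_2$ are linearly independent. Since they are analytic and a binary quadratic form factors over $\C$, the functions $u_1^2,u_1u_2,u_2^2$ are linearly independent too. After multiplying $B$ by a constant matrix, we may assume that $\int uu^t\,dx=\pi/\beta$ times the identity, for some $\beta>0$.

It is convenient to diagonalize $J$. Let
\[
Q=\begin{pmatrix}1&1\\i&-i\end{pmatrix},\quad\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
and put $N=-\beta Q^{-1}Juu^tQ$. Then $BQ$ conjugates $S_{E+\beta\zeta,v+\beta g}$ to
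\begin{equation}\label{A}
A(x,\zeta,g)=1+(\zeta-g(x))N(x),\qquad\int_\T N\,dx=\pi i\sigma_3 .
\end{equation}
In these coordinates, complex conjugation becomes
\[
F^\#(x,\zeta)=\sigma_1\overline{F(x,\overline\zeta)}\sigma_1 ,
\]
and $N^\#=N$. A vector $W$ corresponds to a non-real line if $|W_1|\ne|W_2|$. Finally, the independence of $u_1^2,u_1u_2,u_2^2$ gives a trigonometric polynomial $\phi$ with
\begin{equation}\label{phi}
\int_\T\phi N\,dx=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad\int_\T\overline\phi N\,dx=\begin{pmatrix}0&0\\1&0\end{pmatrix};
\end{equation}
the second identity follows from the first by applying $\#$.

\section{A Dirac equation with two narrow gaps}
The two gaps will have the labels $0$ and $k$. We first choose $k$. Let $\|t\|_\T$ be the distance from $t$ to $\Z$. Given an integer $k$ with $k\alpha\equiv\delta\bmod1$, $0<\delta<1/2$, and given $\theta\in(0,1]$, define
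\begin{gather*}
\omega(j)=h\min_{l\in\Z}\left(|j-lk|+\theta|lk|\right),\qquad\Lambda=e^{\theta h|k|},\qquad\Theta=\Lambda/\delta,\\
\mathcal H=\{j\in\Z:\|j\alpha\|_\T\le3\delta\}\setminus\{lk:|l|\le3\}.
\end{gather*}
The weight $\omega$ is even and subadditive, and
\begin{equation}\label{om}
\theta h|j|\le\omega(j)\le h|j|,\qquad e^{\omega(lk)}\le\Lambda^{|l|}.
\end{equation}
The set $\mathcal H$ contains the labels of the gaps that we will have to close. The next lemma says that these are of very high order.

\begin{Lemma}\label{L3.1}
There are $\theta\in(0,1]$ and a sequence of integers $k$, depending only on $\alpha$, such that $|k|\to\infty$, $\delta\to0$, and eventually
\begin{equation}\label{high}
e^{\omega(j)}\ge\Theta^{40}\quad\text{for all }j\in\mathcal H .
\end{equation}
\end{Lemma}
\begin{proof}
We take $k=\pm q_n$, where $q_n$ is a continued fraction denominator of $\alpha$ and the sign is chosen so that $\delta=\|q_n\alpha\|_\T$. Recall that $1/(2q_{n+1})\le\delta\le1/q_{n+1}$, and that $\|j\alpha\|_\T\ge\delta$ for $0<|j|<q_{n+1}$.

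Suppose first that $q_{n+1}/q_n\to\infty$ along a subsequence. Use this subsequence and $\theta=1$, so that $\omega(j)=h|j|$. If $j\in\mathcal H$, then $\|(j-lk)\alpha\|_\T<\delta$ for some $|l|\le3$, and thus $|j|\ge q_{n+1}-3q_n$. Since $\log\Theta\le hq_n+\log(2q_{n+1})$, this gives \eqref{high}.

Otherwise, there is a $b\in(0,1)$ with $\|j\alpha\|_\T\ge b/|j|$ for all $j\ne0$. Take $\theta=10^{-4}b$. Let $j\in\mathcal H$, and let $l$ attain the minimum in the definition of $\omega(j)$. If $|l|\ge80$, then $\omega(j)\ge80\log\Lambda$. If $|l|<80$ and $\delta$ is small, then $j\ne lk$, and $\|(j-lk)\alpha\|_\T\le83/|k|$. So $\omega(j)\ge hb|k|/83\ge80\log\Lambda$ in this case also. Finally, $\Theta\le\Lambda|k|/b\le\Lambda^2$ eventually.
\end{proof}

From now on, $k$ is a large member of this sequence. The symbols $O(\cdot)$ and $o(1)$ refer to the limit $|k|\to\infty$, and constants may depend on $\alpha,h,N,\phi$, but not on $k$.

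For a bounded domain $G\subseteq\C$, let $\W_\omega(G)$ be the Banach algebra of functions $f(x,s)=\sum\widehat f_j(s)e(jx)$ with holomorphic coefficients and
\[
\|f\|_\omega=\sum_je^{\omega(j)}\sup_{s\in G}|\widehat f_j(s)|<\infty .
\]
We write $\W_\omega$ if there is no parameter $s$, and we use the same notation for matrices and for the weight $\omega/2$. By \eqref{high},
\begin{equation}\label{gain}
\|f\|_{\omega/2}\le\Theta^{-20}\|f\|_\omega\quad\text{if $\widehat f$ is supported by $\mathcal H$.}
\end{equation}

Now put $\mu=\Lambda^{-2}$ and $D=\{s:|s-1/2|<1\}$. Our model is the periodic Dirac equation
\begin{equation}\label{dirac}
\Psi'(y)=\pi i\begin{pmatrix}s&-\mu(1+e(y))\\\mu(1+e(-y))&-s\end{pmatrix}\Psi(y).
\end{equation}
Let $T(y,s)$ be its transfer matrix from $y$ to $y+\delta$. We will always substitute $y=kx$, so that $x\mapsto x+\alpha$ becomes $y\mapsto y+\delta$. We have $\det T=1$ and $T^\#=T$. The off-diagonal part of the coefficient has norm $O(\mu\Lambda)=o(1)$, so Duhamel's formula gives
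\begin{equation}\label{TU}
T=U+o(\delta)\quad\text{in }\W_\omega(D),\qquad U=e^{\pi i\delta s\sigma_3}.
\end{equation}

Equation \eqref{dirac} has gaps of size about $\mu$ at $s=0$ and $s=1$. We parametrize the band between them by the quasimomentum $\xi$. Put
\[
\eta=\mu/20,\qquad\mathcal R=\{\xi:|\Re\xi|<2,\ |\Im\xi|<\eta\},\qquad w=e(\delta\xi/2),
\]
and write $f^*(y,\xi)=\overline{f(y,-\overline\xi)}$. The map $s(\xi)$ below, defined on the annulus $\{|\Im\xi|<\eta\}/2\Z$, is our substitute for the Joukowski map of \cite{RZ}.

\begin{Lemma}\label{L3.2}
There are functions $s(\xi)\in D$ and $Y(y,\xi),Z(y,\xi)\in\C^2$, holomorphic on $|\Im\xi|<\eta$ and $1$-periodic in $y$, with the following properties.

{\rm(a)} The function $s$ is even, $2$-periodic, and real on $\R$. Moreover, $\det(Y,Z)=1$ and
\[
T(y,s(\xi))Y(y,\xi)=w\,Y(y+\delta,\xi).
\]

{\rm(b)} We have $\sigma_1Y^*=Y$, $\sigma_1Z^*=-Z$, and, for a fixed choice of sign,
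\[
Y(y,\xi+2)=\pm e(-y)Y(y,\xi),\qquad Z(y,\xi+2)=\pm e(y)Z(y,\xi).
\]

{\rm(c)} $Y,Z=O(\Lambda)$ in $\W_\omega(\mathcal R)$.

{\rm(d)} For $-1\le\xi\le1$, each of $Y_1,Y_2$ is a bounded multiple of a single exponential $e(ly)$, up to $O(\mu)$ in the unweighted algebra $\W_0$. If $0\le\xi\le1$, then $Y_1=c_0+O(\mu)$, and if $-1\le\xi\le0$, then $Y_2=c_1+O(\mu)$, with real numbers whose squares are at least $1/3$.

{\rm(e)} At $\xi=1/2$, we have $Y=(\pm1,0)^t+O(\mu)$, $s=1/2+o(1)$, and $s'\ne0$.
\end{Lemma}
\begin{proof}
Try $\Psi=e(\xi y/2)Y$, with $Y_1=\sum c_{2l}e(ly)$ and $Y_2=\sum c_{2l+1}e(ly)$. Then \eqref{dirac} becomes the eigenvalue equation $\mathcal J(\xi)c=sc$ for the Jacobi matrix
\[
(\mathcal Jc)_n=d_nc_n+\mu(c_{n-1}+c_{n+1}),\qquad d_{2l}=\xi+2l=-d_{2l+1}.
\]

Let $\xi$ be real, and choose $m\in\Z$ with $|\xi-m|\le1/2$. Let $\nu\in\{0,1\}$ have the parity of $m$. At the two sites $n=-m,1-m$, which we call \textit{central}, the diagonal entries are $\nu\pm(\xi-m)$. At all other sites, $|d_n-\nu|\ge3/2$.

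The central block is coupled to the rest with strength $\mu$. So $\mathcal J$ has exactly two eigenvalues within distance $5/4$ of $\nu$. By the Schur complement formula, and by continuity in the strength of that coupling, they are
\begin{equation}\label{ev}
\nu\pm\sqrt{(\xi-m)^2+\mu^2}+O(\mu^2).
\end{equation}
Exactly one of them lies in $(0,1)$. This is $s(\xi)$. It is simple, and its distance from the rest of the spectrum is at least $\mu$. Let $c(\xi)$ be a real unit eigenvector, continuous on $\R$.

We extend these by analytic perturbation theory \cite{Kato}. Let $\xi_0\in\R$ and $|\xi-\xi_0|<\eta$. Let $\Pi(\xi)$ be the Riesz projection of $\mathcal J(\xi)$ for the circle of radius $\mu/2$ about $s(\xi_0)$. Since $\|\mathcal J(\xi)-\mathcal J(\xi_0)\|<\mu/20$, we have $\|\Pi(\xi)-\Pi(\xi_0)\|\le1/9$. Also, $\Pi^t=\Pi$. Thus
\[
c(\xi)=\frac{\Pi(\xi)c(\xi_0)}{(c(\xi_0)^t\Pi(\xi)c(\xi_0))^{1/2}}
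\]
continues $c$ holomorphically to the strip, with $\sum c_n^2=1$ and $\|c\|_{\ell^2}\le2$. The eigenvalue satisfies $|s(\xi)-s(\xi_0)|<\mu/2$.

At the sites that are not central for $\Re\xi$, we have $|d_n-s|\ge1/2$, and thus $|c_n|\le2\mu(|c_{n-1}|+|c_{n+1}|)$. By iterating this, we obtain
\begin{equation}\label{dec}
|c_n|\le2(4\mu)^{r(n)},
\end{equation}
where $r(n)$ is the distance from $n$ to the central sites.

Next, $d_n(\xi+2)=d_{n+2}(\xi)$ and $d_n(-\xi)=d_{1-n}(\xi)$. So $s$ is even and $2$-periodic, and
\[
c_n(\xi+2)=\pm c_{n+2}(\xi),\qquad c_n(-\xi)=c_{1-n}(\xi).
\]
To check the sign in the second identity, use the equation at the site $1$,
\begin{equation}\label{site}
(s+\xi)c_1=\mu c_0+O(\mu^2)\qquad(|\xi|\le1/2),
\end{equation}
which shows that $c_0(0)$ and $c_1(0)$ have the same sign. The claims about $Y$ in (a), (b), (c) follow.

Define
\[
\Delta=Y_1(y)Y_1(-y)+Y_2(y)Y_2(-y),\qquad Z=\frac1\Delta\begin{pmatrix}-Y_2(-y)\\Y_1(-y)\end{pmatrix}.
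\]
The $l$th Fourier coefficient of $\Delta$ is $\sum_nc_nc_{n-2l}$. It equals $1$ for $l=0$. For $l\neq0$ it is $O(|l|(4\mu)^{|l|})$, by \eqref{dec}. So $\Delta=1+O(\mu\Lambda)$ in $\W_\omega(\mathcal R)$, and the claims about $Z$ follow from those about $Y$.

One central site is even and the other is odd, so \eqref{dec} gives the first statement of (d). If $0\le\xi\le1/2$, then \eqref{ev} and \eqref{site} show that $|c_1|\le|c_0|+O(\mu)$. Hence $c_0^2\ge1/2-O(\mu)$. For $1/2\le\xi\le1$, use the site $-1$ in the same way. The case $\xi\le0$ follows by symmetry. Finally, $c_1(1/2)=O(\mu)$ by \eqref{site}. Together with \eqref{ev} and the formula $s'=\sum(-1)^nc_n^2$, this gives (e).
\end{proof}

\section{A normal form}
We now conjugate \eqref{A} to the model, for $\zeta$ of order $\delta$. This is a version of the familiar elimination of non-resonant modes; compare \cite{El,HY}. The modes $0,\pm k$ are adjusted with the help of the potential, and those from $\mathcal H$ are left over as an error.

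\begin{Proposition}\label{P4.1}
There are a real $g_1=o(\delta)$ in $\W_\omega$, bounded holomorphic functions $\zeta(s)=\delta(s+o(1))$ and $\tau(s)=o(1)$ on $D$, and matrix functions $P,\widetilde N,\mathcal E_0\in\W_\omega(D)$ such that, for every $g$,
\begin{equation}\label{nf}
\frac{P(x+\alpha,s)^{-1}A(x,\zeta(s),g_1+g)P(x,s)}{1+\delta\tau(s)}=T(kx,s)\left(1+\mathcal E_0-g\widetilde N\right).
\end{equation}
The functions $\zeta,\tau$ are real on $D\cap\R$, the matrices are invariant under $\#$, and
\[
\|P-1\|_\omega=o(1),\qquad\|\widetilde N-N\|_\omega=o(1),\qquad\|\mathcal E_0\|_{\omega/2}\le\Theta^{-20}.
\]
\end{Proposition}
\begin{proof}
We begin by averaging. A trigonometric polynomial with mean zero is the coboundary of another one. So we can find matrix valued trigonometric polynomials $X_0=X_0^\#$, changing sufficiently slowly with $k$, such that
\[
\|N-\pi i\sigma_3-X_0(\cdot+\alpha)+X_0\|_h\to0,\qquad\delta\|X_0\|_h^2\to0 .
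\]
Put $P_0=1+\delta tX_0$. Then
\begin{align*}
A_1(x,t,g)&:=P_0(x+\alpha)^{-1}A(x,\delta t,\delta g)P_0(x)\\
&=1+\delta\left(\pi it\sigma_3+F_0(x,t)-g(x)N_1(x,t)\right).
\end{align*}
Here $F_0$ and $N_1-N$ are holomorphic in $|t|<5$, with values in $\W_h$, and they are uniformly $o(1)$. By expanding in powers of $t$, we may substitute $t=s+\kappa(s)$ with $\|\kappa\|_\infty\le1$. The results are $o(1)$ in $\W_\omega(D)$ and depend holomorphically on $\kappa$.

We want to solve
\begin{equation}\label{nf1}
A_1(x,s+\kappa,g)(1+X)=(1+\delta\tau)(1+X(\cdot+\alpha))T+\delta\mathcal E
\end{equation}
for $u=(X,\kappa,\tau,g,\mathcal E)$. Here $\kappa,\tau\in H^\infty(D)$, $g\in\W_\omega$, and $X,\mathcal E\in\W_\omega(D)$ are matrices, with $\widehat{\mathcal E}$ supported by $\mathcal H$. Divide \eqref{nf1} by $\delta$ and use \eqref{TU}. The equation becomes $\mathcal Lu+\mathcal N(u)=0$, with
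\[
\mathcal Lu=\delta^{-1}\left(UX-X(\cdot+\alpha)U\right)+\pi i\kappa\sigma_3-\tau-gN-\mathcal E
\]
and $\|\mathcal N(u)\|\le o(1)+O(\|u\|^2)$ for $\|u\|\le1$.

We claim that $\mathcal L$ has a right inverse of norm $O(1)$. Apart from factors $e(\pm\delta s/2)$, its first term multiplies the $j$th Fourier coefficient of $X$ by
\[
\frac{1-e(j\alpha)}\delta,\qquad\frac{e(\delta s)-e(j\alpha)}\delta,\qquad\frac{e(-\delta s)-e(j\alpha)}\delta
\]
in the diagonal entries, the $(1,2)$ entry, and the $(2,1)$ entry, respectively. For $j\notin\mathcal H$, these multipliers are uniformly bounded away from zero on $D$, with two kinds of exceptions. The diagonal multiplier vanishes for $j=0$. For $l=0,1$, the $(1,2)$ multiplier with $j=lk$ and the $(2,1)$ multiplier with $j=-lk$ have one simple zero, at $s=l$. These last four functions are still uniformly bounded away from zero on $\partial D$.

To solve $\mathcal Lu=F$, we first choose
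\[
g=\phi\,(a_0+a_1e(kx))+\overline\phi\,(b_0+b_1e(-kx))
\]
so that the four corresponding coefficients of $F+gN$ vanish at these zeros. By \eqref{phi}, the linear system for $a_0,a_1,b_0,b_1$ is a perturbation of the identity. In the norm inherited from $\W_\omega$, the perturbation is bounded by a constant times
\[
\sum_{|j|\ge|k|}e^{h|j|}\left(\|(\phi N)\widehat{\ }_j\|+\|(\overline\phi N)\widehat{\ }_j\|\right)=o(1).
\]
So $g$ exists, and $\|g\|_\omega=O(\|F\|_\omega)$. Next, we use $\kappa,\tau$ to remove the diagonal part of the zeroth coefficient, and $\mathcal E$ to remove the modes from $\mathcal H$. Finally, we divide what is left by the multipliers to obtain $X$. The maximum principle bounds the four exceptional quotients. This proves the claim.

Lemma \ref{L2.1}, with a suitable $r=o(1)$, now gives a solution $u=o(1)$ of \eqref{nf1} that is invariant under $\#$. Take $g_1=\delta g$, $\zeta=\delta(s+\kappa)$, and $P=P_0(1+X)$, with $t=s+\kappa$ in $P_0$. Since $A$ is affine in $g$, we obtain \eqref{nf}, with
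\[
\mathcal E_0=\frac{\delta\,T^{-1}(1+X(\cdot+\alpha))^{-1}\mathcal E}{1+\delta\tau},\qquad\widetilde N=\frac{T^{-1}P(\cdot+\alpha)^{-1}NP}{1+\delta\tau}.
\]
The bound on $\mathcal E_0$ follows from \eqref{gain}.
\end{proof}

\section{Proof of Theorem \ref{T1.4}}
We now pass to the annulus by substituting $s=s(\xi)$. Let $\widetilde A_g(x,\xi)$ denote the right-hand side of \eqref{nf}. We look for an invariant line spanned by
\[
V=Y+\rho Z .
\]
For this line to be $2$-periodic in $\xi$, we require that $\rho(x,\xi+2)=e(-2kx)\rho(x,\xi)$, that is,
\begin{equation}\label{twist}
\widehat\rho_j(\xi+2)=\widehat\rho_{j+2k}(\xi).
\end{equation}
Let $\mathcal X$ be the Banach space of functions that are holomorphic on $|\Im\xi|<\eta$, satisfy \eqref{twist}, and have finite norm in $\W_{\omega/2}(\mathcal R)$.

The Riccati equation for $\rho$ is $\mathcal F(\rho,g)=0$, where
\[
\mathcal F(\rho,g)=w\det\left(\widetilde A_g(x,\xi)V(x,\xi),\,V(x+\alpha,\xi)\right).
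\]
By Lemma \ref{L3.2}(b), this is a polynomial map $\mathcal X\times\W_{\omega/2}\to\mathcal X$, and
\begin{equation}\label{real}
\mathcal F(-\rho^*,\overline g)=-\mathcal F(\rho,g)^* .
\end{equation}
We expand the determinant, using Lemma \ref{L3.2}(a) and $\det T=1$. This gives $\mathcal F=\mathcal L+\mathcal N$, with
\begin{gather*}
\mathcal L(\rho,g)=w^2\rho(\cdot+\alpha)-\rho+gb,\\
b=\det(Y,\widetilde NY)=\widetilde N_{21}Y_1^2-\widetilde N_{12}Y_2^2+(\widetilde N_{22}-\widetilde N_{11})Y_1Y_2 .
\end{gather*}
The operator $\mathcal L$ also has the symmetry \eqref{real}. Each term of $\mathcal N$ either contains $\mathcal E_0$ or is at least quadratic in $u=(\rho,g)$, and it contains two factors from $Y,Z$. So Lemma \ref{L3.2}(c) shows that
\begin{equation}\label{Nb}
\|\mathcal N(u)\|\le\Theta^2\left(\Theta^{-20}+\|u\|^2\right)\qquad(\|u\|\le1).
\end{equation}

The following lemma is the step that needs the annulus.

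\begin{Lemma}\label{L5.1}
The operator $\mathcal L:\mathcal X\times\W_{\omega/2}\to\mathcal X$ has a linear right inverse of norm at most $\Theta^6$.
\end{Lemma}

Before proving it, we show how it gives the theorem.

\begin{proof}[Proof of Theorem \ref{T1.4}]
By \eqref{Nb}, Lemma \ref{L2.1} applies with $K=\Theta^6$ and $r=\Theta^{-9}$. So $\mathcal F(\rho,g)=0$ has a solution of norm at most $\Theta^{-9}$, and by \eqref{real} we may take $g$ real. According to \eqref{nf}, the vector $W=PV$ spans a line that is invariant under $A(x,\zeta(s(\xi)),g_1+g)$, provided that $W\ne0$.

At $\xi=1/2$, Lemma \ref{L3.2}(c),(e) gives $W=(\pm1,0)^t+o(1)$, uniformly in $x\in\T$. Thus $|W_2|<|W_1|$ for all $x\in\T$ and all $\xi$ in a complex neighborhood of $1/2$. The function $\zeta(s(\xi))$ is real for real $\xi$. Its derivative at $\xi=1/2$ is not zero, by Lemma \ref{L3.2}(e) and Cauchy's estimate for $\zeta$. So
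\[
z=E+\beta\zeta(s(\xi))-\beta\zeta(s(1/2))
\]
is a holomorphic coordinate near $\xi=1/2$, and it covers a disk about $E$. Put
\[
\widetilde v=v+\beta\left(g_1+g-\zeta(s(1/2))\right).
\]
Then $BQW$ spans a non-real invariant line of $S_{z,\widetilde v}$ that is continuous in $x$ and holomorphic in $z$. As we noted after Lemma \ref{L1.1}, this is a solution of \eqref{ric} of the required kind.

Finally, \eqref{om} shows that $\|\widetilde v-v\|_{\theta h/2}=O(\delta)\to0$. The preliminary change of $v$ in Proposition \ref{P2.2} was arbitrarily small in $\W_h$. So the theorem holds with $\gamma=\theta/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L5.1}]
Given $f\in\mathcal X$, we must solve
\begin{equation}\label{div}
\left(e(j\alpha+\delta\xi)-1\right)\widehat\rho_j(\xi)=(f-gb)\widehat{\ }_j(\xi),\qquad j\in\Z .
\end{equation}
We first choose $g$ so that the right-hand side vanishes at the zeros of the first factor. These zeros are real and simple. By \eqref{twist}, it is enough to consider those in $[-1,1)$. Let $\mathcal S$ be the set of $j$ for which there is such a zero, and call this zero $\xi_j$. We try
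\[
g=\sum_{j\in\mathcal S}a_j\phi_j(x)e(jx),\qquad\phi_j=\begin{cases}\overline\phi&\xi_j\ge0\\\phi&\xi_j<0 .\end{cases}
\]
The conditions then read
\[
\sum_{j\in\mathcal S}\Gamma_{ij}a_j=\widehat f_i(\xi_i)\quad(i\in\mathcal S),\qquad\Gamma_{ij}=(\phi_jb)\widehat{\ }_{i-j}(\xi_i).
\]
We solve this system in $\ell^1(\mathcal S)$ with the weight $e^{\omega/2}$. In this space, the right-hand side has norm at most $\|f\|$.

If $i,j\in\mathcal S$, then $\|(i-j)\alpha\|_\T<2\delta$. So either $i-j\in\mathcal H$ or $i-j\in\{0,\pm k\}$. We have $\|\phi_jb\|_\omega=O(\Lambda^2)$, so by \eqref{gain} and the subadditivity of $\omega$, the entries of the first kind form an operator of norm $O(\Lambda^2\Theta^{-20})$. The entries of the second kind form $2\times2$ blocks. Indeed, $\mathcal S$ splits into the pairs $\{j,j+k\}$ with $\xi_j\in[0,1)$ and $\xi_{j+k}=\xi_j-1$.

To evaluate these blocks up to $o(1)$, we may replace $\widetilde N$ by $N$. We may also replace $Y_1,Y_2$ by the single exponentials from Lemma \ref{L3.2}(d). The Fourier coefficients of $\phi N$ and $\overline\phi N$ at non-zero multiples of $k$ are $o(1)$, and those at zero are given by \eqref{phi}. Hence, uniformly for $\xi\in[-1,1]$ and $l=0,\pm1$,
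\[
(\overline\phi b)\widehat{\ }_{lk}=(Y_1^2)\widehat{\ }_{lk}+o(1),\qquad(\phi b)\widehat{\ }_{lk}=-(Y_2^2)\widehat{\ }_{lk}+o(1).
\]
The square of a single exponential $e(l'kx)$ has no mode $\pm k$, so the off-diagonal entries of the blocks are $o(1)$. The diagonal entries are $c_0^2+o(1)$ if $\xi_j\ge0$ and $-c_1^2+o(1)$ if $\xi_j<0$. By Lemma \ref{L3.2}(d), the blocks have uniformly bounded inverses.

The two weights in a pair differ by a factor of at most $\Lambda$. So the block diagonal part of $\Gamma$ has an inverse of norm $O(\Lambda)$, and by a Neumann series so does $\Gamma$. We have found $g$, depending linearly on $f$, with
\[
\|g\|_{\omega/2}=O(\Lambda)\|f\|,\qquad\|f-gb\|=O(\Lambda^3)\|f\| .
\]

Now \eqref{div} defines functions $\widehat\rho_j$ that are holomorphic on the whole strip and satisfy \eqref{twist}. We estimate $\widehat\rho_j$ on $\mathcal R$ by the maximum principle. Use a rectangle whose horizontal sides are $\Im\xi=\pm\eta'$, with $\eta'\uparrow\eta$. Choose its vertical sides in $2\le|\Re\xi|\le3$, at distance at least $1/2$ from the zeros of $e(j\alpha+\delta\xi)-1$. This is possible because the zeros are $1/\delta$ apart. On the boundary, this divisor is at least a constant times $\delta\eta'$.

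By \eqref{twist}, the values of $(f-gb)\widehat{\ }_j$ on the larger rectangle are bounded by those of the coefficients with indices $j$, $j\pm2k$ on $\mathcal R$. This shift of the index changes the weight by a factor of at most $\Lambda$. Summing over $j$, we obtain
\[
\|\rho\|=O\!\left(\frac\Lambda{\delta\eta}\right)\|f-gb\|=O\!\left(\frac{\Lambda^6}\delta\right)\|f\| .
\]
Since $\Lambda^6/\delta=o(\Theta^6)$, the lemma follows.
\end{proof}

\section{Small potentials and general potentials}
It remains to find elliptic energies. For small potentials, we can write them down.

\begin{proof}[Proof of Theorem \ref{T1.2}]
Let $h_1=h/\gamma$. For small $\lambda\ne0$, define elements of $\W_{h_1}$ by
\begin{gather*}
p(x)=1+\lambda\cos2\pi x,\qquad q(x)=\left(p(x)p(x+\alpha)-3/4\right)^{1/2},\\
v(x)=1-\frac{q(x)+q(x-\alpha)}{p(x)}.
\end{gather*}
Then $v=-\lambda(1+2\cos2\pi\alpha)\cos2\pi x+O(\lambda^2)$ in $\W_{h_1}$. So $v$ is small, and it is not constant because $\alpha$ is irrational.

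The function $r=r_1+ir_2$, with $r_1=q/p$ and $r_2=\sqrt3/(2p)$, satisfies $r(x)+1/r(x-\alpha)=1-v(x)$. Thus $S_{1,v}(x)$, acting as a linear fractional transformation, sends $r(x-\alpha)$ to $r(x)$. Put
\[
B(x+\alpha)=r_2(x)^{-1/2}\begin{pmatrix}r_2(x)&r_1(x)\\0&1\end{pmatrix}.
\]
Then $B(x+\alpha)^{-1}S_{1,v}(x)B(x)$ fixes $i$, so it is a rotation. It is close to a constant in $\W_{h_1}$, so its angle belongs to $\W_{h_1}$. Hence $E=1$ is $h_1$-elliptic. Now apply Theorem \ref{T1.4}, with a perturbation small enough to keep the potential non-constant, and then Lemma \ref{L1.1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1.3}]
We use the following theorem of Avila, Fayad, and Krikorian \cite{AFK}: if $\alpha$ is irrational and $v$ is real analytic, then for almost every $E$ with $L(E)=0$, the cocycle $S_{E,v}$ is analytically conjugate to a cocycle of rotations.

If the conjugacy is only periodic up to a sign, multiply it by $R_{x/2}$. The angle of rotation is periodic because $S_{E,v}$ is homotopic to a constant. So such an $E$ is $h$-elliptic for some $h>0$, and (b) follows from Theorem \ref{T1.4} and Lemma \ref{L1.1}.

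Conversely, suppose that (b) holds and $L(E)>0$. For irrational $\alpha$, the Lyapunov exponent is continuous in the analytic cocycle \cite{BJ,AJS}. So for large $n$, the potential $v_n$ is non-constant and has a positive Lyapunov exponent on an interval contained in $\Sigma(v_n)$. This contradicts \cite[Theorem 1.1]{GJY3}, which states that the intersection of the spectrum with the closure of $\{L>0\}$ is a Cantor set for every non-constant analytic potential and every irrational frequency.
\end{proof}

We end with some comments on the scope of these results. There is no conflict with the stability of Cantor spectrum near the almost Mathieu operator \cite{GJY1,GJY2}. The type I condition refers to the first turning point of the complexified Lyapunov exponent. Our perturbations are small only on a strip on which the unperturbed exponent at $E$ vanishes identically, and such a strip does not reach this turning point.

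We have not tried to optimize $\gamma$; the proof gives $\gamma=1/2$ if the partial quotients of $\alpha$ are unbounded. Theorem \ref{T1.3} leaves a null set of energies undecided. Finally, our correction may need infinitely many Fourier modes, with only exponential decay. So the method does not decide whether a non-constant trigonometric polynomial, or an entire potential, can have an interval in its spectrum.

\end{document}
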